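# A sextic lower bound for the Hilbert numbers, via piecewise systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H(n)$ be the supremum of the number of limit cycles of planar polynomial vector fields of degree at most $n$. We prove that $H(n)\ge 10^{-12}n^6$ for all large $n$. The best previous lower bound had order $n^4$. The cycles are hyperbolic and nested, and they are first constructed in a piecewise system with six zones. We also show that continuous piecewise linear systems with $N$ zones can have on the order of $N^2$ limit cycles. Finally, we show that a polynomial upper bound for $H(n)$, as asked for in Smale's thirteenth problem, would imply $\mathrm{VP}\ne\mathrm{VNP}$.

## 1. Introduction

### Known results

Piecewise linear systems are a standard model for Hilbert's sixteenth problem. For two zones separated by a line, Carmona, Fernández-Sánchez and Novaes proved that there is at most one limit cycle when there is no sliding [3], and at most eight crossing limit cycles in general [4]. A preprint of Xu and Yu [18] gives the sharp bound three.

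For many zones, the lower bounds I know are linear in the number of zones. For example, for continuous Liénard systems with $n+1$ strips, Cai, Chen, Jin and Lu [2] show that the maximum lies between $3n-4$ and $2^{28(n+1)^2}$.

For Hilbert's problem itself, a preprint of OpenAI [12] asserts that $H(n)<\infty$, without an effective bound. We do not use that result. The central quantitative question is how fast $H(n)$ grows, and Smale [15] asked whether $H(n)\le n^q$ for a universal $q$. The successive lower bounds are:

- order $n^2\log n$, by Christopher and Lloyd [5], with a logarithmic improvement by Qin and Sun [14];
- order $n^{2.221}$, by Liu, Qin and Sun [9];
- order $n^4$, by Lundberg [10], who proved $H(12m)\ge m^4$ for $m\ge2$.

### New results

**Theorem A.** *Let $k\ge2$ be even, and let $s$ be a positive integer with $s^2>27k+9$. Then some real planar polynomial vector field of degree at most $19s$ has at least $k^3-k$ nested hyperbolic limit cycles. Consequently,*
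$$\liminf_{n\to\infty}\frac{H(n)}{n^6}\ \ge\ \frac1{19^6\cdot27^3}\ >\ 10^{-12}.$$

**Theorem B.** *There is $c>0$ such that, for all large $N$, some continuous piecewise linear vector field on the plane, with at most $N$ convex polygonal zones, has at least $cN^2$ limit cycles.*

As usual, "linear" means affine on each zone.

**Theorem C.** *There is an absolute constant $C$ with the following property. Let $F=\sum_{i=1}^k\prod_{j=1}^m f_{ij}$ be nonzero, where each $f_{ij}\in\mathbb R[x]$ has at most $t$ monomials and arbitrary degree. Then $F$ has at most*
$$1+2H\big(\lceil C\sqrt{km^3t}\,\rceil\big)$$
*distinct real zeros.*

Koiran's real $\tau$-conjecture [8] states that the number of real zeros of such an $F$ is bounded by a polynomial in $kmt$. By work of Koiran [8] and Tavenas [17], it implies Valiant's conjecture that $\mathrm{VP}\ne\mathrm{VNP}$ over $\mathbb C$.

**Corollary.** *A positive answer to Smale's question implies the real $\tau$-conjecture, and hence $\mathrm{VP}\neq\mathrm{VNP}$ over $\mathbb C$.*

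Smale's question is not settled here. The constants are not optimized, and Theorem A overtakes [10] only in degrees of several thousand and above.

### The idea behind Theorem A

We construct a rational function $\Phi$ of degree $3k$ and sum $\theta^{m+1}\Phi'(\theta)$ over the roots of $\Phi(\theta)=h$, with $m=k^2$. Because $\Phi$ has a pole of order $k$ at infinity, this sum is a polynomial in $h$ of degree at most $k+1$. After the positive roots are subtracted, the remainder is dominated by one complex conjugate pair. It changes sign $m-1$ times on each of $k$ intervals.

A planar flow can perform this subtraction. Its orbits visit the positive roots in turn. The large exponent $m$ enters as an eigenvalue ratio, so it does not raise the degree. The resulting system has degree $O(k)$ in one variable and bounded degree in the other. A change of variables then reduces the total degree to $O(\sqrt k)$.

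Several ingredients have precedents. The smoothing in Lemma 2 is a rational version of Sotomayor–Teixeira regularization [16], with scales separated as in Viro's patchworking. Sums over a fibre go back to Abel, and short identities between very high powers occur in Newman and Slater [11]. Compositions of powers and translations are a known model for return maps; see Panazzolo [13]. Computing formulas by commutators follows the idea of Ben-Or and Cleve [1].

## 2. From piecewise systems to polynomial systems

A polynomial vector field has *bidegree at most $(d,e)$* if both components have degree at most $d$ in $x$ and at most $e$ in $y$.

A *$p\times q$ grid system* is a bounded open rectangle, cut into cells $(x_{i-1},x_i)\times(y_{j-1},y_j)$ for $1\le i\le p$ and $1\le j\le q$, with a polynomial field $Z_{ij}$ on each cell. A polynomial field on a large rectangle is a $1\times1$ grid system.

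A *crossing arc* is a compact piece of trajectory in the rectangle that avoids the grid vertices and meets the grid lines finitely often. At each meeting, the normal components of the two adjacent fields must be nonzero and of the same sign. These are crossing trajectories in Filippov's sense [7].

We say that a grid system *has $N$ sign changes* if there are a compact smooth transversal arc $\Sigma$ inside one cell, and $N$ compact subintervals of its interior with disjoint interiors, such that:

- every point of these intervals has a first return to $\Sigma$, along a crossing arc, at an interior point of $\Sigma$;
- the displacement $\Pi-\mathrm{id}$ of the return map $\Pi$ has strictly opposite signs at the two ends of each interval.

For smooth fields this property is stable under perturbations that are uniformly small on a large compact set.

**Lemma 1.** *If a polynomial field $V$ has $N$ sign changes, then $V+\mu V^\perp$ has at least $N$ hyperbolic limit cycles for some arbitrarily small $\mu$.*

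*Proof.* For small $\mu$ the displacement has a zero inside each of the $N$ intervals. Put $V_\mu=V+\mu V^\perp$. By the variational equation, the $\mu$-derivative of the displacement is a nonzero multiple of an integral of $V_\mu\wedge\partial_\mu V_\mu=|V|^2$ against a positive weight. It therefore never vanishes; this is the basic property of rotated fields [6]. By Sard's theorem, for almost every small $\mu$ all the zeros are simple. ∎

**Lemma 2 (smoothing).** *If a $p\times q$ grid system of bidegree at most $(d,e)$ has $N$ sign changes, then so does a polynomial field of bidegree at most $\big((d+3)p,\ (e+3)q\big)$.*

*Proof.* For $T>1$ and $u>0$ put
$$\phi(u)=x_0+\sum_{i=1}^p(x_i-x_{i-1})\frac{u}{u+T^{2i}},\qquad \tau_i(u)=\frac{u}{u+T^{2i+1}}\quad(0<i<p),$$
with $\tau_0=1$ and $\tau_p=0$. The map $\phi$ is an increasing diffeomorphism of $(0,\infty)$ onto $(x_0,x_p)$. The functions $\chi_i=\tau_{i-1}-\tau_i$ are nonnegative and sum to $1$. Moreover,
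$$x_i-\phi(u)\le (x_i-x_0)\,T^{2i}/u,\qquad \phi(u)-x_i\le(x_p-x_i)\,u/T^{2i+2}.$$
Hence, as $T\to\infty$, the function $\tau_i\circ\phi^{-1}$ tends to the indicator of $\{x>x_i\}$, uniformly away from $x_i$.

Define $\psi(v)$ and $\tilde\chi_j(v)$ in the same way for the second variable. On the rectangle put
$$Z_T(x,y)=\sum_{i,j}\chi_i(u)\tilde\chi_j(v)Z_{ij}(x,y),\qquad x=\phi(u),\quad y=\psi(v).$$
These smooth fields have three properties.

1. They are uniformly bounded.
2. They converge to $Z_{ij}$ uniformly on compact subsets of each open cell.
3. Near a crossing point of an edge, their normal components have the crossing sign and stay bounded away from zero for large $T$.

The third holds because, near such a point, $Z_T$ differs by $o(1)$ from a convex combination of the two adjacent fields.

By properties 1 and 3, an orbit traverses the $\varepsilon$-neighbourhood of such an edge in time $O(\varepsilon)$ and moves a distance $O(\varepsilon)$ while doing so. Inside a cell, apply property 2 and Gronwall's inequality with the Lipschitz constant of $Z_{ij}$. Let $T\to\infty$ and then $\varepsilon\to0$. It follows that if $z_T\to z$ and $z$ starts a crossing arc, the $Z_T$-orbits of $z_T$ converge to that arc. By compactness, the return maps are defined on our $N$ intervals for large $T$ and converge uniformly to $\Pi$. So $Z_T$ has $N$ sign changes.

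It remains to count degrees. The denominator $A$ of $\phi$ has degree $p$, and $\phi'=A_1/A^2$ with $\deg A_1\le2p-2$. The $\chi_i$ have a common denominator $A_2$ of degree $p-1$. All three polynomials are positive for $u>0$. Define $B,B_1,B_2$ likewise in $v$.

The components of $(P,Q)=A^dA_2B^eB_2\,Z_T$ are polynomials in $(u,v)$, of degree less than $(d+1)p$ in $u$ and less than $(e+1)q$ in $v$. In the coordinates $(u,v)$, the field $Z_T$ is a positive multiple of $(A^2B_1P,\ B^2A_1Q)$. This polynomial field has the stated bidegree. ∎

**Lemma 3 (folding).** *Suppose that a polynomial field of bidegree at most $(a,b)$ has $N$ sign changes, and that $a<s^2$ for a positive integer $s$. Then a polynomial field of total degree at most $(b+3)s$ has $N$ sign changes.*

*Proof.* Expanding the exponents of $x$ in base $s$, write the field as $\big(P(x,x^s,y),\,Q(x,x^s,y)\big)$. Here $P$ and $Q$ have degree less than $s$ in each of their first two arguments, and at most $b$ in the third. For small $\varepsilon>0$ the field
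$$\dot x=P(x,x^s+\varepsilon y,y),\qquad \dot y=Q(x,x^s+\varepsilon y,y)$$
still has $N$ sign changes. In the global coordinates $(x,v)$, with $v=x^s+\varepsilon y$, it becomes
$$\dot x=P,\qquad \dot v=sx^{s-1}P+\varepsilon Q,$$
where $P$ and $Q$ are evaluated at $\big(x,v,(v-x^s)/\varepsilon\big)$. Its total degree is at most $3(s-1)+bs$. ∎

In all three lemmas, the new return arcs can be taken arbitrarily close to the old ones, up to the indicated changes of coordinates.

## 3. A trace with a rapidly oscillating remainder

Fix an even $k\ge2$ and put $m=k^2$. For a large parameter $M$, let $r_\nu=M^{2\nu}$ for $1\le\nu\le3k$, and define
$$\Phi(x)=\sum_{i=1}^{k}\frac{i}{1+r_{2i-1}/x+x/r_{2i}}\;+\;\frac{x}{r_{2k+1}}\prod_{\nu=2k+2}^{3k}\Big(1-\frac{x}{r_\nu}\Big).$$
This rational function has denominator
$$D(x)=\prod_{i=1}^k\big(r_{2i-1}+x+x^2/r_{2i}\big),$$
which is positive for $x\ge0$. Its numerator has degree $3k$, so it has a pole of order $k$ at infinity. Also $\Phi(0)=0$, and $\Phi(x)\to-\infty$ as $x\to+\infty$ because $k$ is even.

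For $h\in\mathbb C$ define
$$S(h)=\sum_{\Phi(\theta)=h}\theta^{m+1}\Phi'(\theta),$$
where the sum runs over all complex roots, with multiplicity.

**Lemma 4.** *$S$ is a real polynomial of degree at most $k+1$.*

*Proof.* Since $S$ is symmetric and rational in the roots, it is a real rational function of $h$. When $h$ is bounded, the roots stay bounded and stay away from the poles of $\Phi$. So $S$ has no finite pole and is a polynomial.

As $h\to\infty$, each root tends to a pole of $\Phi$. Near a finite pole, $\theta$ is bounded and $\Phi'(\theta)=O(|h|^2)$. Near infinity, $|\theta|=O(|h|^{1/k})$ and $\theta\Phi'(\theta)=O(|h|)$. Hence $S(h)=O(|h|^{m/k+1})=O(|h|^{k+1})$. ∎

For $1\le j\le k$ put
$$h_j(\alpha)=j\Big(1-\frac{2\cos\alpha}{M}\Big),\qquad I_j=\Big\{h_j(\alpha):\ \frac{\pi}{2m}\le\alpha\le\pi-\frac{\pi}{2m}\Big\}.$$
We call $h_j\big((l-\tfrac12)\pi/m\big)$, for $1\le l\le m$, the *test points* of $I_j$.

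**Proposition 5.** *For all sufficiently large $M$, the following hold for every $j$.*

(a) *For $h\in I_j$, the positive roots of $\Phi(\theta)=h$ are simple and can be labelled $\theta_{2j+1}<\dots<\theta_{3k}$. They satisfy*
$$\frac{r_\nu}{2k}<\theta_\nu<2k\,r_\nu,\qquad \operatorname{sign}\Phi'(\theta_\nu)=(-1)^{\nu+1}.$$

(b) *The function*
$$R_j(h)=S(h)-\sum_{\nu=2j+1}^{3k}\theta_\nu^{m+1}\Phi'(\theta_\nu)$$
*has strictly alternating signs at the $m$ test points of $I_j$.*

*Proof.* Put $\rho=M^{4j-1}$, the geometric mean of $r_{2j-1}$ and $r_{2j}$. As $M\to\infty$, the following limits hold locally uniformly for $z\in\mathbb C\setminus\{0,-1\}$:
$$\Phi(r_{2i-1}z)\to\frac{iz}{1+z},\qquad \Phi(r_{2i}z)\to\frac{i}{1+z}\qquad(1\le i\le k),\tag{1}$$
$$\Phi(r_{2k+1}z)\to z,\qquad \frac{\Phi(r_\nu z)}{C_\nu}\to z^{\nu-2k-1}(1-z)\qquad(2k+2\le\nu\le3k),\tag{2}$$
$$M\big(\Phi(\rho z)-j\big)\to-j(z+1/z).\tag{3}$$
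Here $C_\nu=\frac{r_\nu}{r_{2k+1}}\prod_{\mu=2k+2}^{\nu-1}(-r_\nu/r_\mu)$, so $|C_\nu|\to\infty$. In (1) and (2), all but one of the summands of $\Phi$ tend to zero. In (3), the $j$-th summand equals $j/\big(1+(z+1/z)/M\big)$ and the others are $O(M^{-3})$.

Take $h=h_j(\alpha)$. Then $h\to j$ and $M(h-j)=-2j\cos\alpha$. Applying Hurwitz's theorem to (1)–(3) gives the following simple roots of $\Phi(\theta)=h$, uniformly in $\alpha$:

| Index | Asymptotic position of the roots |
|---|---|
| $1\le i\le k,\ i\ne j$ | $r_{2i-1}\,j/(i-j)$ and $r_{2i}\,(i-j)/j$ |
| $\nu=2k+1$ | $j\,r_{2k+1}$ |
| $2k+2\le\nu\le3k$ | $r_\nu$ |
| the complex pair | $\rho\, e^{\pm\sqrt{-1}\,\alpha}$ |

These are $2(k-1)+k+2=3k$ distinct roots, so there are no others.

Each root in the first three rows is the only root in a disc centred on the real axis, so it is real. Those with $i<j$ are negative. The other real roots are positive, and their limiting ratios $\theta_\nu/r_\nu$ lie in $[1/k,k]$. Since $\Phi(0)=0<h$, the signs of $\Phi'$ at the positive roots alternate, starting with $+$. This proves (a).

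The function $R_j$ is the contribution to $S$ from the negative roots and the complex pair. A negative root has modulus $O(\rho M^{-3})$, and $\theta\Phi'(\theta)=O(1)$ there by (1). So the negative roots contribute $O(\rho^mM^{-3m})$.

At the root near $\rho e^{\sqrt{-1}\alpha}$, differentiating (3) gives $M\theta\Phi'(\theta)\to-2\sqrt{-1}\,j\sin\alpha$. Adding the conjugate contribution, we obtain
$$M\rho^{-m}R_j\big(h_j(\alpha)\big)\longrightarrow4j\sin\alpha\,\sin m\alpha .$$
At the $l$-th test point $\sin m\alpha=(-1)^{l-1}$. This proves (b). ∎

## 4. Proof of Theorem A

Fix $M>16k^3$ so large that Proposition 5 holds. The intervals $I_j$ are then disjoint and lie in $(\frac12,k+\frac12)$. We construct a piecewise system whose first-order displacement approximates $R_j$ on $I_j$, for all $j$ at once.

### 4.1. The system

Let $x_*$ be the largest real zero of $\Phi$. It exceeds every $\theta_\nu$, because $\Phi(\theta_\nu)>0$ and $\Phi(+\infty)=-\infty$. Put
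$$\Lambda=8k^2,\qquad X=\Lambda x_*,\qquad Y=\Lambda^m,\qquad Y'=Y+k+1+\max_{[0,x_*]}|\Phi|,\qquad c_\nu=3k\,r_\nu .$$
By Proposition 5(a),
$$r_\nu/M<\theta_\nu<c_\nu<\Lambda\theta_\nu<Mr_\nu.\tag{4}$$
The intervals $(r_\nu/M,Mr_\nu)$ are disjoint, and the $\nu$-th one contains $c_\nu$. On that interval the polynomial
$$\sigma(x)=-\prod_{\mu=1}^{3k-1}(Mr_\mu-x)$$
has sign $(-1)^\nu$. For $\eta>0$ put
$$b(x)=\frac m\pi\sum_{\nu=1}^{3k}(-1)^\nu c_\nu^m\,\frac{\eta}{(x-c_\nu)^2+\eta^2}.$$

Finally, choose a polynomial $f$ of degree at most $k+1$ such that
$$\int_{\pi/2}^{3\pi/2}f(r\cos\varphi)\cos\varphi\,d\varphi=-S(Y'-Y-r)\qquad\text{for all }r.\tag{5}$$
This is possible by Lemma 4, since $\int_{\pi/2}^{3\pi/2}\cos^{l+1}\varphi\,d\varphi\ne0$ for every $l\ge0$.

For a small parameter $\delta$, consider the following system with six zones.

| Zone | Region | Field $(\dot x,\dot y)$ |
|---|---|---|
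| left | $x<0$ | $\big(Y'-y+\delta f(x),\ x\big)$ |
| right | $x>X$ | $(Y'-y,\ x-X)$ |
| return | $0<x<X,\ y>Y'$ | $(-1,\ 0)$ |
| upper | $0<x<X,\ Y<y<Y'$ | $\big(\Lambda,\ -\Phi'(x/\Lambda)\big)$ |
| middle | $0<x<X,\ 1<y<Y$ | $\sigma(x)\big(x,\ my+\delta x\,b(x)\big)$ |
| lower | $0<x<X,\ y<1$ | $\big(1,\ -\Phi'(x)\big)$ |

Multiply the last three fields by $D(x/\Lambda)^2$, by $\prod_\nu\big((x-c_\nu)^2+\eta^2\big)$ and by $D(x)^2$, respectively. These factors are positive on the closed zones, so the oriented orbits do not change. The three fields become polynomial, of degrees at most $5k$, $9k$ and $5k$ in $x$.

Restricted to a sufficiently large rectangle, this is therefore a $3\times4$ grid system of bidegree at most $(9k,1)$.

### 4.2. The orbits for $\delta=0$

Use the section
$$\Sigma=\big\{(X/2,\ 2Y'-Y-h):\ \tfrac12\le h\le k+\tfrac12\big\}$$
in the return zone, with coordinate $h$. The upper and lower zones have the first integrals $y-Y+\Phi(x/\Lambda)$ and $y-1+\Phi(x)$. We call their values the *level*.

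Start at $h\in I_j$. The orbit proceeds as follows.

1. It moves left to $x=0$ and makes a half-turn of radius $r=Y'-Y-h$ about $(0,Y')$. It enters the upper zone at $(0,Y+h)$, with level $h$.
2. It follows the graph $y=Y+h-\Phi(x/\Lambda)$ to the point $(\Lambda\theta_{2j+1},Y)$.
3. For odd $\nu$, it descends along $y=(x/\theta_\nu)^m$ from $(\Lambda\theta_\nu,Y)$ to $(\theta_\nu,1)$, since $\sigma<0$ on this arc by (4). It then follows $y=1+h-\Phi(x)$ through the lower zone to $(\theta_{\nu+1},1)$.
4. For even $\nu$, it ascends along $y=(x/\theta_\nu)^m$ from $(\theta_\nu,1)$ to $(\Lambda\theta_\nu,Y)$, since $\sigma>0$ on this arc. It then continues through the upper zone at level $h$.
5. Steps 3 and 4 alternate for $\nu=2j+1,\dots,3k$. Since $3k$ is even, the orbit then reaches $(X,Y+h)$. It makes a half-turn about $(X,Y')$ and returns to its starting point.

At the $\nu$-th passage through $y=1$ and $y=Y$, both adjacent vertical components have sign $(-1)^\nu$, by Proposition 5(a) and (4). The table shows that the passages through $x=0$, $x=X$ and $y=Y'$ are also transversal crossings.

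So each of these closed orbits is a crossing arc. Each winds once around the point $(X/2,Y')$.

### 4.3. The first variation

Fix $\eta$. For small $\delta$, the orbits starting in $I_j$ are crossing arcs with the same itinerary, and the return map $\Pi$ is smooth in $(h,\delta)$. The value of $h$ changes only in the left and middle zones.

**Left zone.** In polar coordinates about $(0,Y')$,
$$\dot r=\delta f(r\cos\varphi)\cos\varphi,\qquad\dot\varphi=1+O(\delta).$$
By (5), the half-turn changes $h=Y'-Y-r$ by $\delta S(h)+O(\delta^2)$.

**Middle zone.** Along an orbit, $\frac{d}{dx}(yx^{-m})=\delta b(x)x^{-m}$. If an orbit arc joins $(\theta,1)$ and $(\Lambda\tilde\theta,Y)$, then
$$\tilde\theta^{-m}-\theta^{-m}=\delta\int_\theta^{\Lambda\tilde\theta}b(x)x^{-m}\,dx.$$
Therefore
$$\tilde\theta-\theta=-\frac\delta m\,\theta^{m+1}\int_\theta^{\Lambda\theta}b(x)x^{-m}\,dx+O(\delta^2).$$
The level is $\Phi(\theta)$ at the lower end and $\Phi(\tilde\theta)$ at the upper end. The $\nu$-th passage goes upward exactly when $\nu$ is even. So it changes the level by
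$$(-1)^\nu\big(\Phi(\tilde\theta)-\Phi(\theta)\big)=-\delta\,\omega_\nu\,\theta_\nu^{m+1}\Phi'(\theta_\nu)+O(\delta^2),$$
where
$$\omega_\nu=\frac{(-1)^\nu}{m}\int_{\theta_\nu}^{\Lambda\theta_\nu}b(x)x^{-m}\,dx.$$

Adding the contributions gives, for $h\in I_j$,
$$\Pi(h)-h=\delta\Big(S(h)-\sum_{\nu=2j+1}^{3k}\omega_\nu\,\theta_\nu^{m+1}\Phi'(\theta_\nu)\Big)+O(\delta^2).\tag{6}$$

By (4), the interval $[\theta_\nu,\Lambda\theta_\nu]$ contains $c_\nu$ in its interior and contains no other $c_\mu$. The Poisson kernel is an approximate identity, so $\omega_\nu\to1$ as $\eta\to0$. Thus the coefficient of $\delta$ in (6) tends to $R_j(h)$.

Recall that $M$ is already fixed and that there are finitely many test points. Choose $\eta$ so small that this coefficient has the sign of $R_j$ at every test point. Then choose $\delta>0$ so small that $\Pi(h)-h$ has the same signs. By Proposition 5(b), the grid system has
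$$k(m-1)=k^3-k$$
sign changes.

### 4.4. Conclusion

Lemma 2 gives a polynomial field of bidegree at most $(27k+9,\,16)$ with $k^3-k$ sign changes. Since $s^2>27k+9$, Lemma 3 gives such a field of total degree at most $19s$. Lemma 1 then gives $k^3-k$ hyperbolic limit cycles without raising the degree.

In the original coordinates, these cycles are close to the loops of §4.2. They are disjoint and all surround $(X/2,Y')$, so they are nested.

For large $n$, take $s=\lfloor n/19\rfloor$ and the largest even $k$ with $27k+9<s^2$. Then $k^3-k\sim n^6/(19^6\cdot27^3)$. ∎

## 5. Piecewise linear systems

### 5.1. Words

An *elementary map* on an interval is a map
$$x\mapsto a+b(cx+d)^r$$
with real constants, where $bcr>0$ and $cx+d>0$ on the interval. It is increasing, and its inverse is elementary. A *word of length $L$* is a composition of $L$ elementary maps.

For $g\in C^\infty(0,\infty)$, let $\ell(g)$ be the least $L$ with the following property. On every compact interval $J\subset(0,\infty)$ there are words $W_\delta$ of length at most $L$ such that
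$$(W_\delta-\mathrm{id})/\delta\to g\quad\text{in }C^\infty(J)\text{ as }\delta\to0^+.$$
Put $\ell(g)=\infty$ if there is no such $L$. Write $[f,g]=fg'-f'g$.

**Lemma 6.** *For real $a,\alpha,\beta$:*

1. $\ell(x^a)\le2$.
2. $\ell(\alpha f+\beta g)\le\ell(f)+\ell(g)$.
3. $\ell([f,g])\le2\ell(f)+2\ell(g)$.
4. *If $U:(0,\infty)\to(0,\infty)$ is a word of length $L$, then $\ell\big((g\circ U)/U'\big)\le\ell(g)+2L$.*

*Proof.* For part 1, use $E^{-1}(E(x)+\delta)$ with $E(x)=x^{1-a}/(1-a)$. If $a=1$, use $(1+\delta)x$.

For the other parts, take families $V_\delta$ for $f$ and $W_\delta$ for $g$ on sufficiently large compact intervals. Composing the two families adds the limits, inverting a family changes the sign of its limit, and rescaling $\delta$ rescales the limit. This gives part 2.

Write $V_\delta=\mathrm{id}+\delta f_\delta$ and $W_\delta=\mathrm{id}+\delta g_\delta$. In the $C^\infty$ topology,
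$$W_\delta\circ V_\delta-V_\delta\circ W_\delta=\delta(g_\delta\circ V_\delta-g_\delta)-\delta(f_\delta\circ W_\delta-f_\delta)=\delta^2\big([f,g]+o(1)\big).$$
So the commutator of $W_{\sqrt\delta}$ and $V_{\sqrt\delta}$ gives part 3. For part 4, use $U^{-1}\circ W_\delta\circ U$. ∎

**Proposition 7.** *There is an absolute constant $C_0$ with the following property. Suppose that $\ell(g)\le L$ and that $g$ has strictly alternating signs at $N+1$ points. Then $H(\lceil C_0\sqrt L\,\rceil)\ge N$. Moreover, some continuous piecewise linear field with at most $C_0L$ convex polygonal zones has at least $N$ limit cycles.*

*Proof.* Let $J_0$ be the interval spanned by the $N+1$ points, and let $J\subset(0,\infty)$ be a compact interval containing $J_0$ in its interior. For small $\delta$, the word $W=W_\delta$ on $J$ maps $J_0$ into the interior of $J$, and $W-\mathrm{id}$ has alternating signs at these points. We realize $W$ as a return map.

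*One square for each elementary map.* Let $E(x)=a+b(cx+d)^r$ be elementary on $[\xi_0,\xi_1]$. Then $E'(x)=B(E(x))/A(x)$, where
$$A(x)=cx+d,\qquad B(y)=rc(y-a).$$
Both are affine and positive on the rectangle $[\xi_0,\xi_1]\times[E(\xi_0),E(\xi_1)]$. Separating variables shows that, inside this rectangle:

- the field $(-A(x),B(y))$ carries $(x,E(\xi_0))$ to $(\xi_0,E(x))$;
- the field $(A(x),-B(y))$ carries $(x,E(\xi_1))$ to $(\xi_1,E(x))$.

After affine rescaling, $E$ is thus the transition map of an affine field between two adjacent sides of a unit square. Either endpoint of the interval may be placed at the common corner, so both left and right turns are available. The field is transversal to both closed sides.

*The circuit.* For some $p=O(\sqrt L)$, a $p\times p$ board contains a closed circuit of distinct squares, with consecutive squares sharing a side, that turns in at least $L$ squares and goes straight in at least two. To obtain one, zigzag along successive pairs of rows and return along the margin.

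Parametrize each crossed side from the left bank of the circuit to the right bank. Place the factors of $W$, in order, in turning squares, identifying successive sides affinely with the successive images of $J$.

After the last factor, use one straight square to pass from the identification with $W(J)$ back to the identification with $J$. This change is an increasing affine map, so it is the transition map of a field of the form $(1,\alpha+\beta y)$. The relevant orbits stay in the square, since $y$ is monotone along them and $W(J_0)\subset\operatorname{int}J$.

In the remaining squares of the circuit, use constant fields realizing the identity. Off the circuit, use the zero field. Take the section in a straight square with a constant field. The return map on $J_0$ is $W$.

This is a grid system of bidegree at most $(1,1)$ with $N$ sign changes. Lemmas 2 and 1 give $H(8p)\ge N$.

*Continuity.* Shrink each square by $\varepsilon$, keeping its field. Cut each of the rectangles filling the gaps into two triangles, and interpolate affinely between the values at their vertices. Extend the field to the plane by composing with the nearest-point projection onto the resulting large square. The new field is continuous and piecewise linear, with $O(p^2)$ convex zones.

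In the gap between consecutive squares of the circuit, the field is a convex combination of four vectors that all point across the gap in the forward direction. So properties 1–3 in the proof of Lemma 2 hold as $\varepsilon\to0$, and the $N$ sign changes persist.

For small $\varepsilon$, the orbits from $J_0$ avoid the vertices and cross every zone boundary transversally. This includes the diagonals of the gaps, which are nearly parallel to the long sides. The return map is therefore analytic on $J_0$. It is not the identity, so its fixed points are isolated and give at least $N$ limit cycles. ∎

### 5.2. Proof of Theorem B

Fix $m\ge2$. Let $G$ be the polynomial of degree $m+1$ defined by
$$G(\cosh\vartheta)=\sinh\vartheta\,\sinh m\vartheta.$$
It is $\xi^2-1$ times a Chebyshev polynomial of the second kind. It vanishes at $1$ and has $m-1$ simple zeros in $(-1,1)$.

On $(1,\infty)$, the map $z(\xi)=\xi+\sqrt{\xi^2-1}$ is a word of length three. It is the composition, in order, of
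$$\xi\mapsto1-\frac2{\xi+1},\qquad \xi\mapsto\sqrt\xi,\qquad \xi\mapsto-1+\frac2{1-\xi}.$$
On this interval $G=(\gamma\circ z)/z'$, where $\gamma(z)=\frac12(z^{1+m}-z^{1-m})$.

For $1\le j\le m$ and a large exponent $K$, put
$$\xi_j(x)=\big(x^K+(2j+1)^K\big)^{1/K}-2j,\qquad g_j=\frac{G\circ\xi_j}{\xi_j'}.$$
The map $\xi_j$ is a word of length two with values in $(1,\infty)$. Lemma 6, applied to $\gamma$ and $U=z\circ\xi_j$, gives $\ell(g_j)\le4+10=14$.

Let $K\to\infty$. For $x>2j+1$, we have $g_j(x)\to G(x-2j)$. For $0<x<2j+1$, we have $\xi_j\to1$ and $(\xi_j-1)/\xi_j'\sim x/K$. Since $G(1)=0$, it follows that $g_j(x)\to0$ there.

Now put
$$g(x)=\sum_{i=1}^m\lambda^iG(x-2i)-\sum_{i=1}^m\lambda^ig_i(x).$$
The first sum is a single polynomial with at most $m+2$ monomials. Hence
$$\ell(g)\le2(m+2)+14m=16m+4.$$

On $(2j-1,2j+1)$, the function $g$ tends pointwise to $\sum_{i\ge j}\lambda^iG(x-2i)$ as $K\to\infty$. Choose $\lambda>0$ small, and then $K$ large. Then $g$ inherits $m-1$ sign alternations from $G(x-2j)$ on each of these $m$ intervals.

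Proposition 7 gives at least $m(m-1)$ limit cycles with $O(m)$ zones. Taking $m$ proportional to $N$ proves the theorem. ∎

### 5.3. Proof of Theorem C

Put $\ell^*(g)=\sup_{a\in\mathbb R}\ell(x^ag)$. By Lemma 6, $\ell^*(f_{ij})\le2t$. The identity
$$2x^afg=[x^af,\ xg]-[x^{a+1}f,\ g]$$
gives $\ell^*(fg)\le4\ell^*(f)+4\ell^*(g)$. Multiplying along a balanced binary tree, we obtain
$$\ell^*\Big(\prod_{j=1}^mf_{ij}\Big)\le4^{\lceil\log_2m\rceil}\cdot2mt\le8m^3t.$$
Hence $\ell(F+\varepsilon)\le8km^3t+2\le10km^3t$ for every real $\varepsilon$.

Suppose that $F$ has $N$ distinct positive zeros. For small $\varepsilon$, each zero of odd multiplicity gives a sign alternation of $F+\varepsilon$. For a suitable sign of $\varepsilon$, at least half of the zeros of even multiplicity give two alternations each. So $F+\varepsilon$ has at least $N$ sign alternations, and Proposition 7 gives
$$N\le H\big(\lceil C_0\sqrt{10km^3t}\,\rceil\big).$$
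Apply the same argument to $F(-x)$, and allow for one more zero at the origin. ∎
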